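# Singularities of mean curvature flow with bounded mean curvature in low dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hypersurface flows that become singular while their mean curvature stays bounded were known only in ambient dimension at least 8. It is conjectured that there are none among closed embedded hypersurfaces of $\mathbb R^4,\dots,\mathbb R^7$. We show that such singularities occur in every ambient dimension at least 4 as soon as any one of the hypotheses *Euclidean*, *closed*, *embedded* is dropped. In particular, every Riemannian metric in dimension at least 4 has arbitrarily $C^\infty$-small perturbations in which an embedded sphere develops such a singularity. We also prove the conjecture itself for generic initial data.

## 1. Introduction

A mean curvature flow of closed $n$-dimensional hypersurfaces can be continued as long as its second fundamental form $A$ is bounded [Hu1]. The *extension problem* [Man, Open Problem 2.4.10] asks whether a bound on the mean curvature $H$ is enough. We say that a smooth flow on a finite interval $[t_0,T)$ has a **bounded-$H$ singularity** if $\sup|H|<\infty$ and $\sup|A|=\infty$.

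### Previous results

- For $n=2$, Li and Wang [LW] proved that closed embedded flows in $\mathbb R^3$ have no bounded-$H$ singularities. See also [LS, BK].
- For $n\ge7$, such singularities exist. Building on Velázquez [Ve] and Guo–Šešum [GS], Stolarski [St] gave noncompact examples in even ambient dimensions. Liu [Liu] gave closed embedded examples in $\mathbb R^{n+1}$ for all $n\ge7$. These examples rest on singular area-minimizing cones, which do not exist for $n\le6$. In higher codimension there are Lagrangian examples [SSu].
- For $3\le n\le6$, bounded-$H$ singularities have been excluded under extra hypotheses, such as a type I bound [LS], bounded Morse index [Han], or bounded $|\nabla H|$ [Vi].

The expected answer in the remaining dimensions is the following, stated in [Han].

**Extension conjecture.** *For $3\le n\le6$, no closed embedded flow in $\mathbb R^{n+1}$ has a bounded-$H$ singularity.*

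It is motivated by Ilmanen's conjecture that tangent flows of embedded hypersurfaces are smooth in these dimensions [Il, Open Problem 3].

### New results

For $n\ge3$, fix any integers $p,q\ge2$ with $p+q=n+1$. Put $\mu=\sqrt{(q-1)/(p-1)}$, and consider the minimal cone
$$C_{p,q}=\{(x,y)\in\mathbb R^p\times\mathbb R^q:\ |y|=\mu|x|\}.$$
It is unstable when $n\le6$.

**Theorem A (closed and embedded).** *Let $(N^{n+1},g_0)$ be any smooth Riemannian manifold with $n\ge3$, and let $U$ be a neighbourhood of a point $o$. For every $k$ and every $\varepsilon>0$ there are*

- *a smooth metric $g$, with $g-g_0$ compactly supported in $U$ and $\|g-g_0\|_{C^k}<\varepsilon$, and*
- *a smooth mean curvature flow $(M_t)_{t\in[-\delta,0)}$ of embedded $n$-spheres in $(U,g)$,*

*such that*
$$\sup_t\max_{M_t}|H|<\infty,\qquad C^{-1}e^{1/|t|}\le\max_{M_t}|A|\le Ce^{1/|t|}.$$
*The only singular point is $o$. The tangent flow there is the static cone $C_{p,q}$ with multiplicity one.*

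**Theorem B (Euclidean and embedded).** *For every $n\ge3$ there is a smooth mean curvature flow of compact embedded hypersurfaces with boundary,*
$$M_t=\{|x|\le1,\ |y|=u(|x|,t)\}\subset\mathbb R^{n+1},\qquad t\in[-\delta,0),$$
*with $\max_{M_t}|H|\le e^{-|t|^{-3}/5}$ and $\max_{M_t}|A|\ge e^{|t|^{-3}}$. Away from the origin, boundary included, the flow extends smoothly to $t=0$, where it equals $C_{p,q}\cap\{|x|\le1\}$.*

**Theorem C (Euclidean and closed).** *For every $n\ge2$ there is an immersed sphere $S^n\to\mathbb R^{n+1}$ whose flow has a bounded-$H$ singularity. The tangent flow at the singular point is a plane of multiplicity two.*

**Theorem D (the conjecture holds generically).** *Let $M$ be a closed connected $n$-manifold with $2\le n\le6$. The smooth embeddings $M\to\mathbb R^{n+1}$ whose flow has a bounded-$H$ singularity form a meagre set in the $C^\infty$ topology.*

Theorem A disproves the Riemannian versions of the extension conjecture and of Ilmanen's smoothness conjecture in ambient dimensions 4 to 7. It does so even for metrics arbitrarily close to the Euclidean one. Theorem B disproves their local versions in Euclidean space.

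Theorem C answers the extension problem negatively for closed immersed hypersurfaces of $\mathbb R^{n+1}$, for every $n\ge2$. Embeddedness is therefore necessary in the Li–Wang theorem. Theorem C also shows that immersed surfaces in $\mathbb R^3$ need not converge smoothly to their tangent flows, which answers a question in [Il, Open Problem 2].

We do not decide the extension conjecture for *all* closed embedded hypersurfaces in the exactly flat metric. Theorems A and B show that any proof of it must be global, and must break down under smooth perturbations of the metric.

### Method

The instability of the cone obstructs the initial value approach of [Ve], so we avoid initial value problems for Theorems A and B.

For Theorem A we take a smooth minimal hypersurface asymptotic to the cone, shrink it to infinite order, and translate it at unit speed. We correct this family so that it solves the flow to infinite order. Because of the translation, the family passes through each point at most twice. This allows the remaining error to be absorbed into a time-independent metric by solving a linear transport equation. Producing singularities by smooth perturbations of the metric is in the spirit of Simon's work on minimal hypersurfaces [Si].

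Theorem B solves the equation sideways, as in the classical constructions of Tychonoff and Jones [Jo] for the heat equation. Theorem C is a shooting argument; compare [AAG].

**Conventions.** A family of hypersurfaces has unit normal $\nu$, mean curvature $H=\operatorname{div}\nu$, normal speed $V$, and *error* $E=V+H$. It is a mean curvature flow when $E=0$. We fix a smooth even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$. Sections 5–7 each have their own auxiliary notation.

## 2. The model hypersurface

The hypersurfaces $\{|y|=u(|x|,t)\}\subset\mathbb R^{n+1}$ move by mean curvature exactly when
$$u_t=\frac{u_{rr}}{1+u_r^2}+\frac{p-1}{r}u_r-\frac{q-1}{u}.\tag{2.1}$$
The stationary solutions are classical; see [ABPRS]. We prove the properties that we need.

**Lemma 2.1.** *Equation (2.1) has a smooth even stationary solution $\psi$ with $\psi(0)=1$, $\psi''(0)>0$, and $\psi'>0$ on $(0,\infty)$. The function $\psi(e^\zeta)$ extends holomorphically to a sector $S=\{|\arg(\zeta-\zeta_0)|\le\vartheta_0\}$ with $0<\vartheta_0<\pi/4$. On $S$, with $r=e^\zeta$:*

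1. *$|\psi|\asymp|r|$, and $|(r\partial_r)^k(\psi-\mu r)|\le C_k$ for all $k\ge0$.*
2. *The linearized stationary equation, written as a first order system for $(v,rv')$, has a uniformly bounded solution operator outwards along the rays of $S$.*

*Proof.* Local existence at $r=0$ is standard, and $p\psi''(0)=q-1$. At a positive zero of $\psi'$ we would have $\psi''>0$. Hence $\psi'>0$ and $\psi\ge1$. Also $\psi''<0$ wherever $\psi'>\mu^2r$, so $\psi$ is global.

In the variable $\zeta=\log r$, the pair $(P,Q)=(\psi/r,\psi')$ satisfies
$$P_\zeta=Q-P,\qquad Q_\zeta=(1+Q^2)\Big(\frac{q-1}{P}-(p-1)Q\Big).\tag{2.2}$$
Put $\varphi=\arctan P$, $d=\arctan Q-\varphi$, and $m(\varphi)=\cos^{p-1}\varphi\,\sin^{q-1}\varphi$. Let $d\tau$ be arclength on the graph of $\psi$ divided by the distance to the origin. Then
$$\varphi_\tau=\sin d,\qquad d_\tau=\frac{m'}{m}\cos d-n\sin d,\qquad (m\cos d)_\tau=nm\sin^2d.$$
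The orbit therefore stays in a compact set $\{m\cos d\ge c\}$. By LaSalle's principle, $(P,Q)\to(\mu,\mu)$.

The linearization of (2.2) at $(\mu,\mu)$ has eigenvalues $\gamma_\pm-1$, where
$$\gamma_\pm^2+(n-2)\gamma_\pm+(n-1)=0,\qquad\text{so that}\qquad 2-n<\operatorname{Re}\gamma_\pm<0.\tag{2.3}$$
Thus, in a suitable Hermitian norm, the flow of (2.2) contracts a small complex ball about $(\mu,\mu)$ at exponential rate greater than $1$. This remains true in complex time directions close to the real one. The holomorphic extension and assertion 1 follow. Assertion 2 follows because $(v/r,v')$ solves the variational equation of (2.2). ∎

Put $\psi_\ell(r)=\ell\psi(r/\ell)$ for $\ell>0$, and $\psi_0(r)=\mu r$. Write $y=R\omega$ with $R=|y|$ and $\omega\in S^{q-1}$.

A positive function $u(\xi,\omega)$, with $\xi\in\mathbb R^p$, defines a hypersurface $\{R=u\}$. We orient it by $\nu=\nabla(R-u)/W$, where $W=|\nabla(R-u)|$. Let $L_\ell$ be the linearization of the Euclidean operator $u\mapsto-WH$ at $\psi_\ell(|\xi|)$. Then $L_\ell v=WJ(v/W)$, where $J=\Delta+|A|^2$ is the Jacobi operator.

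Let $C^{k,1/2}_\gamma$ be the usual scale-invariant Hölder spaces. The weight is $|\xi|^\gamma$ on the cone, and $(1+|\xi|)^\gamma$ on $\Sigma=\{R=\psi(|\xi|)\}$.

**Lemma 2.2.** *There is a discrete set $\Gamma\subset\mathbb R$ such that, for $\gamma\in(0,\infty)\setminus\Gamma$, the operators $L_0,L_1:C^{2,1/2}_\gamma\to C^{0,1/2}_{\gamma-2}$ have bounded right inverses.*

*Proof.* We use the standard theory of elliptic operators on cones and asymptotically conical manifolds; see [LM], and [Mar] for Hölder spaces. It states that, for $\gamma$ outside a discrete set:

- on the cone, $J$ is an isomorphism between these spaces;
- on $\Sigma$, $J$ is Fredholm, and its range is the annihilator of the Jacobi fields in $C^{2,1/2}_{2-n-\gamma}$.

It remains to show that a Jacobi field on $\Sigma$ which is $O(r^{2-n})$ vanishes. Let $f(r)$ be one of its coefficients in spherical harmonics of bidegree $(k,l)$ on $S^{p-1}\times S^{q-1}$. Then
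$$Jf=\Big(\frac{k(k+p-2)}{r^2}+\frac{l(l+q-2)}{\psi^2}\Big)f.$$
If $k=l=0$, then $f=0$: by (2.3), no nonzero solution of this ODE decays so fast.

Translations give the positive solutions $h=\psi'/W$ for bidegree $(1,0)$ and $h=1/W$ for bidegree $(0,1)$. Use the first if $k\ge1$, and the second if $k=0$ and $l\ge1$. Then
$$\operatorname{div}\big(h^2\nabla(f/h)\big)=c\,hf\qquad\text{with } c\ge0.$$
Multiply by $f/h$ and integrate. The boundary terms vanish, since $f=O(r^k)$ at $0$ and $f=O(r^{2-n})$ at infinity. Hence $f/h$ is constant, and its decay forces $f=0$. ∎

By local Schauder estimates, these right inverses are also bounded between the corresponding spaces with more derivatives.

## 3. A solution to infinite order

Choose Fermi coordinates $X=(x,y)\in\mathbb R^p\times\mathbb R^q$ along a geodesic through $o$. Thus $o$ is the origin, and the coefficients of $g_0$ are Euclidean on the $x_1$-axis. Let $\mathbf e$ be the unit vector of that axis. Put
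$$\lambda(t)=\begin{cases}e^{1/t},&t<0,\\0,&t\ge0,\end{cases}\qquad \rho=\sqrt{|\xi|^2+\lambda(t)^2},\qquad u_0=\psi_{\lambda(t)}(|\xi|),\qquad L=L_{\lambda(t)}.$$
For a small fixed $r_0$, we work on
$$D=\{(\xi,\omega,t):|\xi|\le r_0,\ |t|\le r_0,\ \rho>0\}.$$
A function $u$ on $D$ defines the translating family
$$M_t=\{(\xi+t\mathbf e,\ u(\xi,\omega,t)\,\omega)\}.\tag{3.1}$$

Let $\mathcal A^\gamma$ be the Fréchet space of smooth functions on $D$ such that
$$|\partial_\xi^\alpha\nabla_\omega^j\partial_t^kv|\le C_{\alpha,j,k,\epsilon}\,\rho^{\gamma-|\alpha|-\epsilon}\qquad\text{for all }\alpha,j,k\text{ and all }\epsilon>0.$$
Put $\mathcal A^\infty=\bigcap_\gamma\mathcal A^\gamma$. We use four elementary facts.

**(A1)** We have $\mathcal A^\gamma\mathcal A^{\gamma'}\subset\mathcal A^{\gamma+\gamma'}$. A smooth function of elements of $\mathcal A^0$ lies in $\mathcal A^0$, provided their values stay in a compact subset of its domain.

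**(A2)** We have $\rho^{\pm1}\in\mathcal A^{\pm1}$, $u_0\in\mathcal A^1$ and $u_0\asymp\rho$. The function $\chi(|\xi|/\lambda)$, extended by zero to $t\ge0$, lies in $\mathcal A^0$. These statements follow from Lemma 2.1, since time derivatives of $\lambda$ cost only powers of $|t|^{-1}=|\log\lambda|$. In particular, $L$ maps $\mathcal A^\gamma$ to $\mathcal A^{\gamma-2}$.

**(A3)** If $v\in\mathcal A^\gamma$ and $\gamma'<\gamma$, then $\chi(\rho/\epsilon)v\to0$ in $\mathcal A^{\gamma'}$ as $\epsilon\to0$. Also $v-\chi(\rho/\epsilon)v\in\mathcal A^\infty$.

**(A4)** If $v\in\mathcal A^\gamma$ vanishes for $t\ge0$, then its defining bounds hold with an extra factor $|t|^N$, for every $N$. Where $|\xi|\ge\lambda(t)$, this is Taylor's theorem on $[t,0]$, along which $\rho\asymp|\xi|$. Where $|\xi|\le\lambda(t)$, it follows from $|t|^{-N}\le C\rho^{-\epsilon}$.

**Lemma 3.1.** *If $f\in\mathcal A^{\gamma-2}$ and $0<\gamma'<\gamma$, there is $v\in\mathcal A^{\gamma'}$ with $Lv-f\in\mathcal A^\infty$.*

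*Proof.* Choose $\gamma'<\gamma_2<\gamma_1<\gamma$ with $\gamma_1,\gamma_2\notin\Gamma$. Working modulo $\mathcal A^\infty$, we may cut off right-hand sides near $|\xi|=r_0$.

For $t\ge0$, apply the right inverse of $L_0$ to $f(\cdot,t)$. This operation commutes with $\partial_t$. The result and all its time derivatives are bounded in $C^{k,1/2}_{\gamma_1}$ for every $k$. Extend it to $t<0$ by Seeley's operator [Se] in the variable $t$, which preserves these bounds. Then multiply by $1-\chi(|\xi|/\lambda)$. We obtain $v_1\in\mathcal A^{\gamma_1}$ such that $f_2=f-Lv_1\in\mathcal A^{\gamma_1-2}$ vanishes for $t\ge0$.

For $t<0$, put $\tilde f(\xi,\omega,t)=\lambda^2f_2(\lambda\xi,\omega,t)$. By (A4), every time derivative of $\tilde f$ has norm $O(|t|^N\lambda^{\gamma_2})$ in $C^{k,1/2}_{\gamma_2-2}(\Sigma)$, for all $k$ and $N$. Let $\tilde v$ be the image of $\tilde f$ under the right inverse of $L_1$, and put $v_2(\xi,\omega,t)=\tilde v(\xi/\lambda,\omega,t)$. Then $Lv_2=f_2$, and
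$$|\partial_\xi^\alpha\nabla_\omega^j\partial_t^kv_2|\le C|t|^N\rho^{\gamma_2-|\alpha|}.$$
So $v_2$ extends by zero to an element of $\mathcal A^{\gamma_2}$. Take $v=v_1+v_2$. ∎

**Proposition 3.2.** *There is $u\in u_0+\mathcal A^{3/2}$, with $|u-u_0|\le u_0/2$, such that the error of the family (3.1) in the metric $g_0$ lies in $\mathcal A^\infty$.*

*Proof.* Let $j(u)$ be the scaled 2-jet, consisting of the functions $\rho^{|\alpha|-1}\partial_\xi^\alpha\nabla_\omega^iu$ with $|\alpha|+i\le2$. After translating by $-t\mathbf e$ and dilating by $1/\rho$, the metric has coefficients $g_0(t\mathbf e+\rho\,\cdot)$. These are smooth in $(\rho,t)$ and Euclidean at $\rho=0$. Therefore
$$\mathcal E(u):=WE=u_t-\partial_{\xi_1}u+\rho^{-1}\Phi\big(\rho,t,\xi/\rho,\omega,j(u)\big).$$
Here $\Phi$ is smooth where $u/\rho>0$, including at $\rho=0$, and $\Phi(0,\cdot)$ is the Euclidean expression for $WH$.

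Each $u_0(\cdot,t)$ defines a Euclidean minimal hypersurface, so $\mathcal E(u_0)\in\mathcal A^0$.

Suppose that $u-u_0\in\mathcal A^{3/2}$, that $v\in\mathcal A^\gamma$ with $\gamma\ge3/2$, and that $u$ and $u+v$ are within $u_0/2$ of $u_0$. The coefficients of the linearization of $\Phi$ then differ from their values at $(\rho,u)=(0,u_0)$ by elements of $\mathcal A^{1/2}$. Hence
$$\mathcal E(u+v)-\mathcal E(u)+Lv\in\mathcal A^{\gamma-3/2}.\tag{3.2}$$

Put $\gamma_i=2+i/4$, and suppose inductively that $\mathcal E(u_i)\in\mathcal A^{\gamma_i-2}$. Lemma 3.1 gives $v_i\in\mathcal A^{\gamma_i-1/4}$ with $Lv_i-\mathcal E(u_i)\in\mathcal A^\infty$. Put $u_{i+1}=u_i+\chi(\rho/\epsilon_i)v_i$. By (3.2), $\mathcal E(u_{i+1})\in\mathcal A^{\gamma_{i+1}-2}$.

By (A3), we can choose the $\epsilon_i$ successively so small that two conditions hold:

- the $i$-th correction is at most $2^{-i-2}u_0$ in absolute value;
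- for each $i$, the series $\sum_{k\ge i}\chi(\rho/\epsilon_k)v_k$ converges in $\mathcal A^{\gamma_i-1/2}$.

Let $u=\lim u_i$. By (3.2), $\mathcal E(u)\in\mathcal A^{\gamma_i-5/2}$ for every $i$. Since $W^{-1}\in\mathcal A^0$, we conclude that $E\in\mathcal A^\infty$. ∎

For this family, the speed $V=(u_t-\partial_{\xi_1}u)/W$ is bounded, and $|A|\asymp\rho^{-1}$ for small $\rho$. Both $|t|$ and $\lambda(t)$ are $o(\sqrt{|t|})$. So the parabolic dilations about $(o,0)$ converge to $C_{p,q}$ with multiplicity one.

## 4. Proof of Theorem A

The *track* of a family of hypersurfaces is $\mathcal T=\{(X,t):X\in M_t\}$. The projection $\pi:\mathcal T\to N$ is a local diffeomorphism exactly where $V\ne0$.

### 4.1 A change of metric

**Lemma 4.1.** *Let $M_t$ be a family in $(N,g)$ with $V\ne0$ on a dense subset of $\mathcal T$. Let $\Pi$ be a field of $k$-planes on $\pi(\mathcal T)$, with $k\in\{1,2\}$, that contains every normal of every $M_t$. Let $g_\Pi$ be a smooth symmetric tensor which, on $\pi(\mathcal T)$, equals $g$ composed with orthogonal projection onto $\Pi$.*

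*Given small functions $m$ and $\phi$, define $a$ and $b$ by $e^{2a}=1+m$ and $(k-1)a+(n+1-k)b=\phi$. Put*
$$\tilde g=g+m\,g_\Pi+(e^{2b}-1)(g-g_\Pi).\tag{4.1}$$
*Then the speed and error with respect to $\tilde g$ are*
$$\tilde V=e^aV,\qquad \tilde E=e^{-a}\,(E+mV+\partial_\nu\phi).$$

*Proof.* Since $\nu\in\Pi$, we have $\tilde\nu=e^{-a}\nu$ and $\tilde V=e^aV$. The volume form is multiplied by $e^{a+\phi}$. Where $V\ne0$, the family is locally a foliation, so
$$\tilde H=e^{-a-\phi}\operatorname{div}(e^{\phi}\nu)=e^{-a}(H+\partial_\nu\phi).$$
The formula for $\tilde E$ follows there, and everywhere by continuity. ∎

Removing the error thus reduces to the *linear* equation $E+mV+\partial_\nu\phi=0$. The difficulty is that $m$ and $\phi$ must be functions on $N$, not on $\mathcal T$.

### 4.2 Folds

Call a zero of $V$ *nondegenerate* if $\partial_tV\ne0$ and $\nabla^{M_t}V\ne0$ there. Near such a point, write $M_t$ as a graph $X_{n+1}=f(X',t)$ with $f_{tt}>0$. The Morse lemma with parameters gives $f=f_*(X')+\tau^2$, where $\tau_t>0$.

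Use the coordinates $(X',\tau)$ on $\mathcal T$ and $(X',X_{n+1}-f_*)$ on $N$. Then $\pi$ is the fold $(X',\tau)\mapsto(X',\tau^2)$, and its image is a half-space $\Omega$. By Whitney's theorem on even functions [Wh], every smooth function on $\mathcal T$ is uniquely of the form $f_0\circ\pi+\tau\,f_1\circ\pi$, with $f_0$ and $f_1$ smooth on $\Omega$. This decomposition is continuous in the $C^\infty$ topology.

Let $t_-\le t_+$ be the two times at which the family passes through a point of $\Omega$. Put
$$s=\tfrac12(t_++t_-),\qquad z=\tfrac14(t_+-t_-)^2,\qquad \sigma=t-s.$$
Whitney's theorem, applied to the function $t$, shows three things: $s$ and $z$ are smooth on $\Omega$; $z$ is a defining function for $\partial\Omega$; and $\sigma/\tau$ is smooth and positive.

The track is the zero set of $F=z-(t-s)^2$. Up to orientation,
$$\nu=\frac{\nabla z+2\sigma\nabla s}{|\nabla F|},\qquad V=\frac{2\sigma}{|\nabla F|}.$$
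The condition $\nabla^{M_t}V\ne0$ says that $\nabla s$ and $\nabla z$ are independent. So $\Pi=\operatorname{span}(\nabla s,\nabla z)$ is a 2-plane field containing both normals.

Decompose $|\nabla F|\,E=e_0+2\sigma e_1$, with $e_0$ and $e_1$ smooth on $\Omega$. Then $E+mV+\partial_\nu\phi$ vanishes on both sheets provided that
$$\langle\nabla z,\nabla\phi\rangle=-e_0,\qquad m=-e_1-\langle\nabla s,\nabla\phi\rangle.\tag{4.2}$$

### 4.3 Near the singular point

**Proposition 4.2.** *Let $M_t$ be the family of Proposition 3.2. There is a smooth metric $g_1$ near $o$ in which $M_t$ is a mean curvature flow, and such that $g_1-g_0$ vanishes to infinite order on $\{y=0\}$. Near $o$, all zeros of $V$ are nondegenerate, with $\partial_tV>0$.*

*Proof.* We work in $\mathcal U=\{|x|<r_0/2,\ 0<R<R_0\}$ with $R_0$ small, and put $\Omega=\pi(\mathcal T)\cap\mathcal U$. Say that a tensor has *order* $k$ if its $j$-th coordinate derivatives are $O(R^{k-j})$ for all $j$. Call it *negligible* if it has every order.

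*Step 1: the track is a fold, uniformly at scale $R$.* On $\mathcal T$ we have
$$|x-t\mathbf e|\le\rho\asymp R.\tag{4.3}$$
Hence $\pi$ is proper over $\mathcal U$, and all visits to a point $X$ occur within time $CR(X)$ of one another.

Take any sequence $(X_i,t_i)\in\mathcal T$ with $R_i=R(X_i)\to0$. Dilate space and time by the *same* factor $1/R_i$ about $(t_i\mathbf e,t_i)$. Along a subsequence, $\lambda(t_i)/R_i\to\ell\in[0,1]$. The correction $u-u_0\in\mathcal A^{3/2}$ scales to zero. So do all time derivatives of $u\in\mathcal A^1$.

Thus the metrics converge to the Euclidean metric, and the tracks converge smoothly on compact subsets of $\{R>0\}$ to
$$\{R=\psi_\ell(|x-t\mathbf e|)\}=\{(t-x_1)^2=G_\ell(R)-|x'|^2\}.$$
Here $x=(x_1,x')$, and $G_\ell$ is defined by $G_\ell(\psi_\ell(r))=r^2$. By Lemma 2.1, $G_\ell$ is smooth and $G_\ell'=2r/\psi_\ell'(r)\asymp R$.

The limit is a two-to-one nondegenerate fold, with $s=x_1$, $z=G_\ell(R)-|x'|^2$, and $\partial_tV>0$ on the fold. These properties persist under smooth perturbation on compact sets. By (4.3), all preimages of points near $X_i$ stay in a fixed compact set after dilation.

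Since the sequence was arbitrary, the following hold when $R_0$ is small.

- The map $\pi$ is a two-to-one nondegenerate fold onto $\Omega$. After dilation by $1/R$, its local charts have uniform size and uniform bounds on all derivatives.
- The tensors $\nabla s$, $\nabla z/R$ and $g_\Pi$ have order $0$.
- We have $\langle\nabla z,\nabla R\rangle\ge cR$.

Because $E\in\mathcal A^\infty$, it follows that $e_0$ and $e_1$ are negligible on $\Omega$.

*Step 2: the transport equation.* Put
$$Y=\frac{\nabla z}{\langle\nabla z,\nabla R\rangle},\qquad e=-\frac{e_0}{\langle\nabla z,\nabla R\rangle}.$$
Then $Y$ has order $0$, $Y(R)=1$, and $e$ is negligible.

Extend $Y,\nabla s,g_\Pi,e,e_1$ from $\Omega$ to $\mathcal U$, keeping their orders. To do this, apply Seeley's operator in the dilated charts and patch with a partition of unity on balls of radius comparable to $R$. Replacing $Y$ by $Y+(1-Y(R))\partial_R$, we retain $Y(R)=1$.

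For $X$ near $o$, let $\gamma_X(\tau)$, $0<\tau\le R(X)$, be the integral curve of $Y$ through $X$, parametrized by $R=\tau$. It stays in $\mathcal U$ because $Y$ is bounded. Define
$$\phi(X)=\int_0^{R(X)}e(\gamma_X(\tau))\,d\tau .$$
Then $Y\phi=e$.

Along the curve, $|D^jY|\le C_j\tau^{-j}$. Gronwall's inequality gives $|D_X\gamma_X(\tau)|\le C(R(X)/\tau)^C$. By induction, $|D_X^j\gamma_X(\tau)|\le C_j\tau^{-N_j}$ for some exponents $N_j$. All derivatives of $e$ along the curve are $O(\tau^N)$ for every $N$. Hence $\phi$ is negligible, and so is the function $m$ defined by (4.2).

Define $g_1$ by (4.1). The tensor $g_1-g_0$ is negligible, so it extends smoothly by zero across $\{y=0\}$ and vanishes there to infinite order. By Lemma 4.1 and (4.2), the error in the metric $g_1$ is zero. ∎

Multiply $g_1-g_0$ by $\chi(|X|/\epsilon)$. Since $g_1-g_0$ vanishes to infinite order at $o$, the product tends to $0$ in $C^\infty$ as $\epsilon\to0$. We may therefore assume that $g_1$ is defined on all of $N$ and is as close to $g_0$ as we wish. The family is a $g_1$-flow in a small coordinate ball $B_{4\eta}\subset U$.

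### 4.4 Closing up

Geometric quantities now refer to $g_1$.

*Step 1: the final time slice.* For small $\eta$, the hypersurface $M_0$ meets $\partial B_{3\eta}$ transversally. Let $\hat M$ be the boundary of $\{R<u(\cdot,\cdot,0)\}\cap B_{3\eta}$, with its corner rounded outside $\overline B_{2\eta}$. It is compact, and it is smooth and embedded away from $o$.

Along a mean curvature flow, $\partial_tV=-\Delta H$ at the zeros of $H$. So Proposition 4.2 shows that, in $\overline B_{2\eta}\setminus\{o\}$,
$$\nabla H\ne0\quad\text{and}\quad\Delta H<0\qquad\text{on }\mathcal N:=\{H=0\}\subset\hat M.\tag{4.4}$$
We now arrange (4.4) everywhere. By jet transversality, a small perturbation outside $\overline B_{2\eta}$ makes $0$ a regular value of $H$.

Let $d$ be the signed distance to $\mathcal N$ in $\hat M$. Let $\beta\ge0$ be a smooth function that vanishes in $B_\eta$ and equals $1$ outside $B_{2\eta}$. Replace $\hat M$ by the normal graph of $c\,\beta\,d^4\chi(d/\epsilon)$.

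On $\mathcal N$, this leaves $H$ and $\nabla H$ unchanged and lowers $\Delta H$ by $24c\beta$. Fix $c$ large. As $\epsilon\to0$, the perturbation tends to zero in $C^3$, so it creates no new zeros of $H$. Thus (4.4) holds on all of $\hat M\setminus\{o\}$.

*Step 2: a family through $\hat M$.* Consider normal graphs over $\hat M\setminus B_{\eta/4}$ that vanish at $t=0$. The flow equation determines their full Taylor series in $t$. Realize this series by Borel's lemma. In $B_\eta\setminus B_{\eta/4}$, the flow already constructed has the same Taylor series, so we can patch the two with a spatial cutoff.

We obtain a family $M_t$, $|t|\le\delta_0$, with these properties.

- It is the previous flow in $B_{\eta/2}$, and $M_0=\hat M$.
- For $t<0$, it is a smooth embedded sphere $(D^p\times S^{q-1})\cup(S^{p-1}\times D^q)$.
- Its error $E$ vanishes in $B_{\eta/2}$, and vanishes to infinite order at $t=0$.
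- By (4.4), all zeros of $V$ at $t=0$ are nondegenerate.

Put $E^\delta=\chi(t/\delta)E$. Then $E^\delta=E$ for $|t|\le\delta$, and $E^\delta\to0$ in $C^\infty$ as $\delta\to0$. All neighbourhoods and cutoffs below are independent of $\delta$.

*Step 3: removing the error near $\mathcal N$.* Decrease $\delta_0$ if necessary. Over a thin neighbourhood of the compact set $\mathcal N'=\mathcal N\setminus B_{\eta/4}$, the track is then a nondegenerate fold. The functions $s,z,e_0,e_1$ of §4.2 are canonically defined on its image, where we use $E^\delta$ in place of $E$. Extend them across $\{z=0\}$ by a fixed Seeley operator.

The field $\nabla z$ is transverse to $\{z=0\}$. So we can solve (4.2) near $\mathcal N'$, with $\phi=0$ on $\{z=0\}$. The solutions $m$ and $\phi$ tend to zero in $C^\infty$ as $\delta\to0$. If the neighbourhood is thin enough, they vanish in $B_{\eta/3}$.

Multiply $m$ and $\phi$ by a cutoff equal to $1$ near $\mathcal N'$, and apply Lemma 4.1. We obtain metrics $g_2^\delta\to g_1$. For $|t|\le\delta$, the error in $g_2^\delta$ is
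$$\hat E^\delta=e^{-a}(E^\delta+mV+\partial_\nu\phi).$$
This function is defined on the whole track and tends to $0$ in $C^\infty$. It vanishes over a fixed neighbourhood of $\mathcal N\cup\{o\}$.

*Step 4: removing the rest.* Delete from $\hat M$ a smaller neighbourhood of $\mathcal N\cup\{o\}$. On the remaining compact set, $V\ne0$. So, for $|t|$ below a fixed constant, the family foliates a neighbourhood of this set.

Apply Lemma 4.1 there to the metric $g_2^\delta$. Take $\Pi=\mathbb R\nu$, $\phi=0$, and $m=-\hat E^\delta/V$ multiplied by a fixed cutoff in $t$, where $\nu$ and $V$ now refer to $g_2^\delta$. We obtain smooth metrics $g^\delta\to g_1$, equal to $g_1$ near $o$, in which $(M_t)_{-\delta\le t<0}$ is an exact mean curvature flow.

Take $g=g^\delta$ with $\delta$ small. Then $|H|=|V|$ is bounded, and the flow is smooth up to $t=0$ away from $o$. The statements about $|A|$ and the tangent flow were established at the end of Section 3. This proves Theorem A. ∎

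## 5. Proof of Theorem B

We solve (2.1) outwards from $r=0$, prescribing $u(0,t)=\lambda(t):=\exp(t^{-3})$ for $t<0$.

### Step 1: the region $r\lesssim t^2$

Put $\kappa=\dot\lambda/\lambda=-3t^{-4}$, $\eta=\lambda^2\kappa$ and $\theta=t^3$. On functions of $(\eta,\theta)$,
$$\lambda^2\partial_t=\eta\mathcal D,\qquad \mathcal D=(2+\tfrac43\theta)\,\eta\partial_\eta-\theta^2\partial_\theta .$$
Write $u=\lambda U(s,\eta,\theta)$ with $s=r/\lambda$. Equation (2.1) becomes
$$U''=(1+U'^2)\Big[\frac{q-1}{U}-\frac{p-1}{s}U'+\eta\,(\mathcal DU+U-sU')\Big].$$
With $U=\psi+v$, this reads
$$\mathcal Lv=\mathcal Q(v)+\eta\,(1+U'^2)(\psi-s\psi'+v-sv'+\mathcal Dv).\tag{5.1}$$
Here $\mathcal L=\partial_s^2+\cdots$ is the linearized stationary operator, and $\mathcal Q$ is the remainder of order at least two.

Let $s$ range over $[0,e^{\zeta_0}]\cup\{e^\zeta:\zeta\in S\}$, on the Riemann surface of the logarithm. Put $\langle s\rangle=1+|s|$. Functions of $s$ are taken continuous on this set and holomorphic inside the sector.

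Suppose that $|f|\le\langle s\rangle^{2k-2}$ with $k\ge1$. We claim that the solution of $\mathcal Lv=f$ with $v(0)=v'(0)=0$ satisfies
$$|v|+\langle s\rangle|v'|\le\frac Ck\langle s\rangle^{2k},\qquad |v'/s|\le C\langle s\rangle^{2k-2},\tag{5.2}$$
with $C$ independent of $k$.

On the interval, $(s^{p-1}v')'=s^{p-1}\big(f+O(|v|+|v'|)\big)$. Gronwall's inequality gives $|v|+|v'|\le C\int_0^s|f|$, which implies (5.2) there. In the sector, use Lemma 2.1(2) and Duhamel's formula along rays. The forcing contributes at most $C\int|s^2f|\,|d\zeta|\le Ck^{-1}\langle s\rangle^{2k}$. This proves the claim.

For series $c=\sum c_{kj}(s)\eta^k\theta^j$ and a small $\epsilon>0$, define
$$\|c\|_m=\sum_{k,j}\epsilon^k\sup_s\,\langle s\rangle^{m-2k}|c_{kj}(s)|.$$
These norms increase with $m$. They satisfy $\|cc'\|_{m+m'}\le\|c\|_m\|c'\|_{m'}$ and $\|\eta c\|_2=\epsilon\|c\|_0$.

Let $\mathcal B$ be the Banach space of series with $\|\cdot\|_2<\infty$ that contain only terms with $k\ge1$ and $j\le k$. For $f\in\mathcal B$, solve $\mathcal Lv=f$ termwise. On terms with $j\le k$, the operator $\mathcal D$ costs a factor $O(k)$, which (5.2) compensates. Hence
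$$\|v\|_0+\|\mathcal Dv\|_0+\|v'\|_1+\|v'/s\|_2\le C\|f\|_2 .$$

The remainder $\mathcal Q(v)$ has two parts. One is $\psi^{-1}$ times a convergent series of order at least two in $(v/\psi,v')$. The other is $-(p-1)(3\psi'+v')v'^2/s$. Also, $\psi-s\psi'$ is bounded.

The right side of (5.1) therefore lies in $\mathcal B$. For small $f$, it has norm at most $C(\|f\|_2^2+\epsilon)$ and Lipschitz constant at most $C(\|f\|_2+\epsilon)$, with $C$ independent of $\epsilon$. For small $\epsilon$, the contraction principle gives a solution of (5.1) with $\|f\|_2\le C\epsilon$.

The series converge when $|\theta|\le1$ and $|\eta|\langle s\rangle^2=3|t|^{-4}(|\lambda|+r)^2\le\epsilon$. So, for some $c>0$ and all small $t<0$, we have a positive solution of (2.1) on $0\le r\le4ct^2$. It is $C^2$ in $x$ and $C^1$ in $t$, hence smooth. It satisfies
$$u(0,t)=\lambda,\qquad |u-\mu r|+r|u_r-\mu|\le C|\lambda|,\qquad |u_t|\le C|\kappa\lambda|.\tag{5.3}$$

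Now fix a small $t_0<0$. Put $r_1=ct_0^2$ and $\sigma_0=c'|t_0|$, where $c'$ is a small constant. On the complex disc $|t-t_0|\le4\sigma_0$,
$$|\arg(-t^{-3})|\le\vartheta_0/2,\qquad|\lambda(t)|\le e^{-|t_0|^{-3}/2}.$$
For $r\in[r_1/2,2r_1]$, it follows that $\log s=\log r-t^{-3}$ lies in $S$. Hence $u(r,\cdot)$ is holomorphic on this disc and obeys the bounds in (5.3) there.

### Step 2: the region $r_1\le r\le 1$

Put $K=1/r_1$, $\alpha=K(u-\mu r)$ and $\beta=u_r-\mu$. Equation (2.1) becomes
$$\alpha_r=K\beta,\qquad \beta_r=\big(1+(\mu+\beta)^2\big)\Big[\frac{\alpha_t}{K}+\frac1r\Big(\frac{q-1}{\mu+\alpha/(Kr)}-(p-1)(\mu+\beta)\Big)\Big].\tag{5.4}$$
The expression multiplying $1/r$ vanishes at $\alpha=\beta=0$, and $1/r\le K$.

For $f=\sum f_k(t-t_0)^k$, put $[f]_\sigma=\sum|f_k|\sigma^k$. This norm is submultiplicative, and $[f_t]_\sigma=\partial_\sigma[f]_\sigma$. With $C_1=1+(\mu+1)^2$, define
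$$\sigma(r)=2\sigma_0-C_1(r-r_1)/K,\qquad \mathcal F(r)=[\alpha]_{\sigma(r)}+[\beta]_{\sigma(r)}.$$
Since $1/K=ct_0^2\ll\sigma_0$, we have $\sigma(r)\ge\sigma_0$ on $[r_1,2]$.

As long as $\mathcal F\le\min(1,\mu/2)$, the decrease of $\sigma$ absorbs the term containing $\alpha_t$. So (5.4) gives $\mathcal F'\le C_2K\mathcal F$. Using the data from Step 1 and $K=O(t_0^{-2})$, we get
$$\mathcal F(r)\le CK\,e^{2C_2K}\,e^{-|t_0|^{-3}/2}\le e^{-|t_0|^{-3}/4}\qquad(r_1\le r\le2).\tag{5.5}$$
In particular, the smallness condition persists.

To construct the solution, truncate (5.4) to Taylor polynomials in $t-t_0$ of a fixed degree. The truncation is a system of ODEs in $r$, and it obeys the same estimate. Let the degree tend to infinity. The theorems of Montel and Arzelà–Ascoli give a solution that is holomorphic for $|t-t_0|<\sigma_0$ and real for real $t$. By (5.4), it is smooth in $r$.

The same estimate, applied to the difference of two solutions on a smaller disc, gives uniqueness among solutions holomorphic in $t$. So the solutions for different $t_0$ agree with each other, and with that of Step 1, where they overlap.

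We obtain $u$ on $[0,1]\times[-\delta,0)$. By (5.3), (5.5) and Cauchy's estimates, $|H|\le|u_t|\le e^{-|t|^{-3}/5}$. By (5.4) and (5.5), all derivatives of $u-\mu r$ tend to zero away from $r=0$. Finally, $|A|\ge1/\lambda$ at $x=0$. ∎

## 6. Proof of Theorem C

The example consists of two slightly overlapping spheres, joined by a small catenoidal neck *inside* the overlap.

### Setup

We consider hypersurfaces in $\mathbb R^n\times\mathbb R\ni(x,z)$ that are invariant under $O(n)$ and under $z\mapsto-z$. Put $r=|x|$. Half of the profile curve starts vertically upwards at the *neck* $(r,z)=(\lambda,0)$. Let $s$ be arclength from the neck, let $(\cos\theta,\sin\theta)$ be the unit tangent, and let $\nu=(-\sin\theta,\cos\theta)$. Along the flow,
$$V=-H=\theta_s+(n-1)\frac{\sin\theta}{r},\qquad (r^{n-1}\sin\theta)_s=Vr^{n-1}r_s.\tag{6.1}$$
Both $V$ and $\cos\theta=\nu_z$ solve
$$\partial_tf=\Delta f+|A|^2f.\tag{6.2}$$
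Let $h(t)$ be the value of $V$ at the neck, so that $\dot\lambda=-h$.

On the unit catenoid, the Jacobi field $z\cos\theta-r\sin\theta=z\cos\theta-r^{2-n}$ is negative at the neck and positive far out. Hence, for some $S\ge3$, the first Dirichlet eigenfunction $\varphi>0$ on $\{|s|<S\}$ satisfies $J\varphi=\mu_0\varphi$ with $\mu_0>0$. Let $\varpi(s)$ denote $r^{n-1}$ on the unit catenoid, and define
$$a(t)=\int_{-S}^SV(\lambda(t)\sigma,t)\,\varphi(\sigma)\varpi(\sigma)\,d\sigma.$$
We extend $V$ evenly across the poles, so that $a$ is always defined.

Constants will be chosen in the order $C_0,\ K,\ \beta_1,\ \Lambda,\ \delta,\ \lambda_0$.

**Initial data.** Fix a smooth function $\zeta$ on $[1,\infty)$ with $\zeta(1)=1$, $\zeta'<0$ on $[1,2)$, and $\zeta=0$ on $[2,\infty)$. For $\beta\in[n,\beta_1]$, solve (6.1) from the neck $(\lambda_0,0)$ with
$$V=-n+\beta\,\zeta(r/\lambda_0).$$
For small $\lambda_0$, this gives a graph over $\lambda_0\le r\le3/4$. As $\lambda_0\to0$, it converges smoothly away from $r=0$ to the unit sphere $z=\sqrt{1-r^2}-1$.

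Glue the graph to that sphere over $0.6\le r\le0.7$, follow the sphere to its south pole, and reflect in $z=0$. The result is a smooth immersed $S^n$ that depends continuously on $\beta$. Let $T=T(\beta)$ be the maximal existence time of its flow.

Let $P$ be the point of the flow, moving normally, that starts on the graph at $r=1/2$. Let $\Gamma_t$ be the arc from the neck to $P$. Call a time $t_1<\min(T,\delta)$ *good* if $h\ge0$ and $a\le K$ on $[0,t_1]$. In that case $\lambda\le\lambda_0$ on $[0,t_1]$.

### Step 1: consequences of a speed bound

Suppose that $t_1$ is good and that $|V|\le\Lambda$ on $[0,t_1]$.

*Near the neck.* By (6.1), the arc $|s|\le S\lambda$, dilated by $1/\lambda$, is $O(\lambda_0\Lambda)$-close in $C^2$ to the unit catenoid. Use the variables $\sigma=s/\lambda$ and $d\tau=dt/\lambda^2$. Since $\partial_t\,ds=-V\theta_s\,ds$, this change of variables adds to (6.2) the drift
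$$\lambda\Big(\int_0^\sigma V\theta_\sigma\,d\sigma-\sigma h\Big)V_\sigma.$$
Therefore, on $|\sigma|\le S$,
$$V_\tau=JV+b_1V_\sigma+b_0V,\qquad \|b_1\|_{C^1}+\|b_0\|_{C^0}\le C\lambda_0\Lambda.\tag{6.3}$$
Integrating by parts gives
$$\frac{da}{d\tau}=\mu_0a+2\varpi(S)|\varphi'(S)|\,V|_{\sigma=S}+O(\lambda_0\Lambda^2).\tag{6.4}$$

*Away from the neck.* Points move by at most $\Lambda\delta$, which we take to be below $1/(4\Lambda)$. Where $r\ge1/(4\Lambda)$, equation (6.1) bounds the principal curvatures by $C(\Lambda)$. The polar cap that starts in $r\le1/(2\Lambda)$ stays in $r\le1/\Lambda$. On it, integrating (6.1) from the pole gives $|\sin\theta|\le\Lambda r/n$, so the curvatures are again bounded.

Thus $|A|\le C(\Lambda)$ on the whole part of the curve that starts beyond the point $r=1/4$ of the graph. The initial data are uniformly smooth there. Interior derivative estimates show that, for small $\delta$ and $\lambda_0$,
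$$|V+n|\le1\ \text{ at }P\text{ and beyond},\qquad \cos\theta\ge\tfrac12\ \text{ at }P.\tag{6.5}$$
By the maximum principle for (6.2), $\cos\theta>0$ on $\Gamma_t$ except at the neck. So $\Gamma_t$ is a graph over $r$.

### Step 2: $|V|\le\Lambda$ up to every good time

By continuity, it suffices to improve the bound $|V|\le\Lambda$ to $|V|\le\Lambda/2$.

On $\Gamma_0$ we have
$$V\ge-n(1-\zeta)\ge-C\min(1,\,r/\lambda_0-1),\qquad \cos\theta\ge c\min\big(1,\sqrt{r/\lambda_0-1}\big).$$
So there is a constant $C_0\ge2(n+1)$, independent of the later constants, such that $V+C_0\cos\theta\ge0$ on $\Gamma_0$. This inequality holds at $P$ by (6.5), and at the neck because $h\ge0$. By the maximum principle,
$$V\ge-C_0\quad\text{on }\Gamma_t.\tag{6.6}$$

Together with $a\le K$, this gives $\int_{-2}^2|V|\,d\sigma\le C(K+C_0)$. The local maximum estimate for (6.3) then gives $|V|\le C(K+C_0+\beta_1)$ on $|\sigma|\le1$.

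At $\sigma=1$ we have $\cos\theta\ge c$, and the same holds initially on the rest of $\Gamma_0$. On the part of $\Gamma_t$ with $\sigma\ge1$, the maximum principle therefore gives $V\le C(K+C_0+\beta_1)\cos\theta$.

None of these bounds depends on $\Lambda$. Together with (6.5), they give $|V|\le\Lambda/2$ once $\Lambda$ is large.

### Step 3: shooting

Let $t_1$ be good. We show that each way of ceasing to be good is strict.

*(i) If $a(t_1)=K$, then $a'(t_1)>0$.* This follows from (6.4) and (6.6), once $K$ is large compared with $C_0$ and $\lambda_0$ is small.

*(ii) If $h(t_1)=0$, then $V<0$ on $\Gamma_t$ for $t$ slightly larger than $t_1$.* In particular, $a(t_1)\le0$.

If $\beta=n$, then $V\le0$ on $\Gamma_0$, and (ii) follows from the strong maximum principle. Suppose that $\beta>n$, and consider $\Gamma_t$ together with its mirror image. On this arc $V$ is even, is negative at the ends, and initially has two simple zeros.

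By Angenent's theorem [An], the number of zeros is nonincreasing, and it drops whenever a multiple zero occurs. At time $t_1$ the neck is a multiple zero. Afterwards, then, $V$ has at most one zero, so $V\le0$. The strong maximum principle gives $V<0$, which proves (ii).

Define two subsets of $[n,\beta_1]$, with $t$ ranging over $[0,\min(T,\delta))$:
$$I_-=\{\beta:\ \text{for some }t,\ h(t)<0\text{ and }a<K\text{ on }[0,t]\},$$
$$I_+=\{\beta:\ \text{for some }t,\ a(t)>K\text{ and }h>0\text{ on }[0,t]\}.$$
They are disjoint. They are open by continuous dependence on the initial data. By (ii), $n\in I_-$. Since $a(0)\ge c\beta-C$, we have $\beta_1\in I_+$ when $\beta_1$ is large.

So some $\beta_*$ lies in neither set. For this value, $h(0)>0$ and $a(0)\le K$. A first time with $h=0$ or $a=K$ would be good, and (i) or (ii) would then place $\beta_*$ in $I_+$ or $I_-$. Hence every $t<\min(T,\delta)$ is good, and $|H|\le\Lambda$ on that interval.

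### Step 4: the flow becomes singular

Take $\beta=\beta_*$, and write $\Gamma_t$ as a graph $z(r,t)$. By (6.1),
$$|\sin\theta-(\lambda/r)^{n-1}|\le\Lambda r/n.$$
For $r\le r_*:=1/(2\Lambda)$, it follows that
$$|z|\le C\lambda|\log\lambda|+C\Lambda r^2,\qquad |A|\le C(\Lambda+\lambda^{n-1}r^{-n}).\tag{6.7}$$
The slope is bounded for $2\lambda\le r\le r_*$.

Suppose that $T>\delta$ along a sequence $\lambda_0\to0$. A subsequence of the graphs then converges on $\{0<|x|<r_*\}\times[0,\delta)$ to a graphical mean curvature flow $z_\infty$. Its initial value is $\sqrt{1-r^2}-1$. It satisfies $|z_\infty|\le Cr^2$, and $D^2z_\infty$ and $\partial_tz_\infty$ are bounded.

So $z_\infty$ is a strong solution across $x=0$. By Schauder theory, it is smooth up to $t=0$. But then $\partial_tz_\infty(0,0)=-n$, whereas $z_\infty(0,t)\equiv0$. This is a contradiction.

Hence $T\le\delta$ for small $\lambda_0$, and $|H|\le\Lambda$ on $[0,T)$. The curvature must blow up at time $T$, so $\lambda(t)\to0$. Since $|\dot\lambda|\le\Lambda$, we get $\lambda(t)\le\Lambda(T-t)$. By (6.7), the tangent flow at the origin is the plane $z=0$ with multiplicity two. The convergence is not smooth, because $|A|\ge1/(\Lambda(T-t))$ at the neck. ∎

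## 7. Proof of Theorem D

Let $\mathcal B_\Lambda$ be the set of embeddings whose flow satisfies $|H|\le\Lambda$ on its whole maximal interval. It is closed, by continuous dependence on the initial data. It suffices to show that it has empty interior. Suppose that it does not.

**A foliation with bounded mean curvature.** Then $\mathcal B_\Lambda$ contains a family of parallel hypersurfaces $M^s$, $|s|\le\epsilon$. The maximal existence time is lower semicontinuous in $s$, so it attains its minimum $T$. After shifting and possibly reversing $s$, we have flows $M^s_t$, for $s\in[0,\epsilon]$ and $t<T$, such that $M^0_t$ becomes singular at time $T$.

Their normal variation in $s$ is a positive solution of (6.2). By the avoidance principle, they are pairwise disjoint and $\operatorname{dist}(M_t^0,M_t^\epsilon)\ge\epsilon$. So they foliate the region $U_t$ between $M^0_t$ and $M^\epsilon_t$. The unit normal field $\nu$ of this foliation satisfies $|\operatorname{div}\nu|\le\Lambda$, and it points into $U_t$ along $M_t^0$.

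**Blow-up.** Choose $x_i\in M^0_{t_i}$ with
$$Q_i:=|A|(x_i,t_i)=\max_{t\le t_i}\max_{M^0_t}|A|\to\infty.$$
The hypersurfaces $Q_i(M^0_{t_i}-x_i)$ have uniformly bounded curvature and curvature derivatives. Their area ratios are bounded by Huisken's monotonicity formula [Hu2], and their mean curvature tends to zero.

A subsequence converges smoothly, with finite multiplicity, to a properly embedded minimal hypersurface with Euclidean area growth. Let $\Sigma$ be the component through the origin. Then $|A_\Sigma|(0)=1$.

**The limit is stable.** Let $K\subset\Sigma$ be a compact connected smooth domain. In a thin tubular neighbourhood of $K$, the dilated hypersurface consists of graphs $f_i^1<\dots<f_i^m$ that tend to zero. The $m+1$ complementary layers lie alternately on its two sides. Since $Q_i\epsilon\to\infty$, the layers on one of these sides are contained in the dilated region $U_{t_i}$, where $\operatorname{div}\nu\to0$ uniformly.

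Such a layer cannot lie between two graphs. If it did, $\nu$ would have inward flux $2\operatorname{Area}(K)+o(1)$ through those graphs, while the volume and the lateral area of the layer tend to zero. This contradicts the divergence theorem.

So, after passing to a subsequence and choosing an orientation, the layer above $f_i^m$ lies in the foliated region. Let $f\ge0$ be small, smooth and supported in the interior of $K$. Apply the divergence theorem to $\nu$ between the graphs of $f_i^m$ and $f_i^m+f$. In the limit,
$$\operatorname{Area}(K)\le\operatorname{Area}(\operatorname{graph}f).$$
Hence $\int|\nabla f|^2\ge\int|A|^2f^2$ for compactly supported $f\ge0$. Replacing $f$ by $|f|$ gives the inequality for all compactly supported $f$. Thus $\Sigma$ is stable.

By Schoen and Simon [SS], a connected, properly embedded, stable minimal hypersurface in $\mathbb R^{n+1}$ with Euclidean area growth is a hyperplane when $n\le6$. This contradicts $|A_\Sigma|(0)=1$.

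Each $\mathcal B_\Lambda$ is therefore nowhere dense, and $\bigcup_{\Lambda\in\mathbb N}\mathcal B_\Lambda$ is meagre. ∎
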